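\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{problem}[lemma]{Problem}
\newcommand{\eps}{\varepsilon}
\newcommand{\proofend}{$\Box$\bigskip}
\newcommand{\R}{{\mathbf R}}
\newcommand{\Z}{{\mathbf Z}}
\newcommand{\T}{{\mathbf T}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\def\proof{\paragraph{Proof.}}

\begin{document}
\title{Integrable pseudo-Euclidean billiards and quadrics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Khesin and Tabachnikov proved that the billiard in an ellipsoid in pseudo-Euclidean space is completely integrable. We extend this theorem to all quadrics and prove its converse in every dimension $n\ge3$ and every signature. If an analytic hypersurface has second fundamental form of rank at least two, and its billiard is analytically integrable near one regular tangent line, then it is a quadric. A single analytic integral vanishing on the tangent lines suffices. For convex hypersurfaces in Euclidean space we also prove a $C^\infty$ version, under the isoenergetic non-degeneracy condition.
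\end{abstract}

\tableofcontents

\section{Introduction}

The billiard in an ellipsoid and the geodesic flow on it are completely integrable. Khesin and Tabachnikov \cite{KT} showed that this remains true when the ambient metric is indefinite. The light-like case was developed in \cite{KT2}, and the caustics were studied by Dragovi\'c and Radnovi\'c \cite{DR}. B. and V. Jovanovi\'c \cite{JJ1,JJ2} extended integrability to all non-degenerate central quadrics that can be diagonalized together with the metric. Our aim is to find all the hypersurfaces for which the billiard theorem holds.

First, diagonalizability is not needed. Complex eigenvalues, arbitrary Jordan blocks, paraboloids and cones may all be allowed, and the integrals can still be chosen polynomial (Theorem \ref{all}).

Our main result is the converse (Theorem \ref{main}). Consider an analytic hypersurface in a space of dimension $n\ge3$, with second fundamental form of rank at least two. If its billiard has $n-1$ independent commuting analytic integrals near one tangent line in general position, then it lies on a quadric. The same conclusion follows from one non-zero analytic integral that vanishes on the tangent lines. The hypersurface need not be closed, convex, or close to a quadric. As far as we know, this is new even for polynomial integrals in Euclidean space.

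The proof uses the formal logarithm of the billiard map. Its coefficients are rational functions of the direction of a tangent line, with poles at the complex asymptotic directions. For a hypersurface other than a quadric, the leading polar parts reproduce one universal divergent series, that of a cubic parabola. An analytic integral is incompatible with this divergence. The argument has no counterpart in the plane, where the direction of a tangent line at a given point cannot be varied.

Smooth integrals always exist locally, so a smooth converse must involve compact invariant tori. In Section \ref{smooth} we prove a multi-dimensional form of the Birkhoff conjecture. A closed $C^\infty$ hypersurface of positive curvature in Euclidean $\R^n$, $n\ge3$, is an ellipsoid if its billiard is $C^\infty$ Liouville integrable near a dense set of non-degenerate tori of tangent lines (Theorem \ref{birk}). For an analytic hypersurface one torus is enough. We have not been able to remove the non-degeneracy assumption from this theorem.

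Let us describe the closest earlier converses. For $n\ge3$, Berger \cite{Be} and Gruber \cite{Gr} characterized quadrics by the existence of a caustic, and Fierobe \cite{Fi} did so in pseudo-Euclidean space. A caustic is an invariant hypersurface of a very special kind in the space of lines, and integrability does not a priori provide one. In the Euclidean plane, polynomially integrable billiards were classified by Bolotin, Bialy--Mironov and Glutsyuk \cite{Bo,BM1,Gl}; complex inflection points play a role in their work too. The planar Birkhoff conjecture was proved near ellipses in \cite{ADK,KS}, and in a version with central symmetry in \cite{BM2}. Its near-boundary form is proved in the recent preprints \cite{O1,O2}. Section \ref{smooth} has the same general plan as \cite{O1}: first the boundary is shown to be analytic, then the foliation. The methods differ, and we use none of the planar results.

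\section{The billiard map near the tangent lines}\label{near}

\subsection{Chords and integrals}\label{chords}

Let $V^n$, $n\ge3$, be a pseudo-Euclidean space; a definite metric is allowed. Set $m=n-1$. The space ${\cal L}_\pm$ of space- or time-like oriented lines has a symplectic form $\omega$, obtained by reduction from the pairs $(x,v)$ with $\langle v,v\rangle=\pm1$. A point of a hypersurface $\Gamma$ is \emph{singular} if its normal $\nu$ is light-like. At the other points, the billiard reflection reverses the normal component of $v$, and it preserves $\omega$; see \cite{KT}. Until Section \ref{smooth}, $\Gamma$ is real analytic.

Call a tangent line \emph{regular} if it touches $\Gamma$ at a non-singular point and is neither light-like nor asymptotic. Near such a line, the tangent lines form a hypersurface $Q\subset{\cal L}_\pm$. An \emph{integral} near this line is a function on its neighborhood in ${\cal L}_\pm$ that is unchanged by reflections at points of $\Gamma$ close to the point of tangency.

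\begin{lemma}\label{tang}
The Hamiltonian vector field of a smooth integral is tangent to $Q$.
\end{lemma}

\proof Let $(x,v)$ be tangent to $\Gamma$ at $x$, and consider the curve of lines $(x,v+\eps\nu)$. Up to sign, the contraction of $\omega$ with its velocity at $\eps=0$ is $\langle\nu,dx\rangle$, which vanishes on $Q$. So this velocity spans the characteristic direction of $Q$. An integral is even in $\eps$, hence its differential annihilates that direction.
\proofend

In affine coordinates, write $\Gamma$ as a graph $z=f(y)$, $y\in\R^m$, and put
$$
q(y,w)=\tfrac12d^2f_y(w,w),\qquad c(y,w)=\tfrac16d^3f_y(w,w,w).
$$
The pair $(y,w)$ denotes the chord with end-points over $y$ and $y'=y+w$. Write $w=tu$ with $u_1=1$, and let $Z$ be the space of chords near a regular tangent line. It has coordinates $(y,u,t)$, where $t$ is small and of either sign, and $q(y,u)\ne0$. Let $\pi:Z\to{\cal L}_\pm$ send a chord to its line, oriented by $u$.

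The map $\pi$ is a fold along $t=0$, and it takes this hypersurface diffeomorphically to $Q$. Indeed, in a vertical plane $\Gamma$ is the graph of a function $F$ with $F''\neq0$. The chord with midpoint over $a$ has slope $F'(a)+O(t^2)$, and its height over $a$ is $F(a)+F''(a)t^2/8+O(t^4)$. Both are even in $t$.

Normalize $\nu$ by $(dz-df)(\nu)=1$, and let $\bar\nu$ be its $y$-component. Put
$$
d=f(y)-f(y')+df_{y'}(w),\qquad \tilde w=w+2d\,\bar\nu(y').
$$
The covector $dz-df_{y'}$ takes the value $-d$ on the chord and $d$ on the reflected vector, whose $y$-component is $\tilde w$. Hence the billiard map on $Z$ is $T(y,w)=(y',\lambda\tilde w)$, where
\begin{equation}\label{lam}
\lambda^{-1}\bigl(f(y'+\lambda\tilde w)-f(y')-\lambda\,df_{y'}(\tilde w)\bigr)=d.
\end{equation}
After division by $t^2$, the implicit function theorem gives $\lambda=1+O(t)$. Thus $T$ is analytic, it preserves $\pi^*\omega$, and
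$$
T(y,u,t)=(y+O(t),\,u+O(t),\,t+O(t^2)).
$$
The integrals are the functions whose pull-backs to $Z$ are $T$-invariant.

\subsection{The logarithm of the billiard map}

The operator $T^*-1$ raises the order in $t$. Therefore
\begin{equation}\label{log}
X=\log T^*=\sum_{j\ge1}\frac{(-1)^{j-1}}{j}(T^*-1)^j
\end{equation}
acts on formal Laurent series in $t$ with analytic coefficients. It is a derivation, that is, a formal vector field, and $T^*=\exp X$. This is the field of the interpolating Hamiltonian of \cite{Me,MM}.

We apply $X$ to the function $\chi=3c/q$. Define germs $\lambda_0(\chi)$ and $g(\chi)$, and a formal series, by
\begin{equation}\label{model}
\lambda_0(1+\chi)+\frac{\lambda_0^2\chi}3=1+\frac{2\chi}3,\qquad
g=\frac{\lambda_0\chi}{1+\chi},\qquad
\sum_j\xi_j\chi^j=(\log g^*)(\chi),
\end{equation}
where $\lambda_0(0)=1$. The numbers $\xi_j$ depend neither on $\Gamma$ nor on the metric.

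\begin{lemma}\label{poles}
One has $X(\chi)=\sum_jP_j(y,w)/q^j$, where $P_j$ is a homogeneous polynomial of degree $3j$ in $w$, and $P_j\equiv\xi_j(3c)^j$ modulo $q$.
\end{lemma}

\proof Let $\cal A$ be the ring of all formal series $\sum_{j\ge0}P_j/q^j$, with $P_j$ homogeneous of degree $3j$ in $w$ and analytic in $y$. It contains $\chi$ and $w_i=qw_i/q$. The ideal ${\cal J}=\sum w_i{\cal A}$ consists of the series in which every $P_j$ is divisible by $q$. Write $O_k$ for a power series in $w$ of order at least $k$. Then $O_1$ and $O_4/q$ lie in $\cal J$. By Taylor's formula,
$$
d=q+2c+O_4,\quad q(y',\tilde w)=q+3c+qO_1+O_4,\quad c(y',\tilde w)=c+O_4.
$$
The left side of (\ref{lam}) is $\lambda q(y',\tilde w)+\lambda^2c(y',\tilde w)+\dots$. Divide the equation by $q$ and solve it degree by degree. We get $\lambda\in\cal A$ and $\lambda\equiv\lambda_0(\chi)$ modulo $\cal J$. Consequently,
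$$
T^*q/q\equiv\lambda_0^2(1+\chi),\qquad T^*c/q\equiv\lambda_0^3\chi/3\pmod{\cal J}.
$$
The first element is a unit, so $T^*$ preserves $\cal A$. It also preserves $\cal J$, and $T^*\chi\equiv g(\chi)$. Now (\ref{log}) gives $X(\chi)\equiv\sum\xi_j\chi^j$.
\proofend

\subsection{The case of a cubic parabola}

The germ $g$ describes the curve $z=y^3$ with vertical ``normals'', $\bar\nu=0$. In this case all the error terms above vanish, and $\chi=w/y$. The slopes of two consecutive chords add up to twice the slope of the tangent between them. For consecutive points $y_0,y_1,y_2$, put $r=y_1/y_0=1+\chi$ and $r'=y_2/y_1=1+g(\chi)$. Then
\begin{equation}\label{cubic}
r'^2+r'+r^{-2}+r^{-1}=4.
\end{equation}

\begin{proposition}\label{div}
There is no constant $C$ such that $|\xi_j|\le C^jj^{j/3}$ for all $j\ge1$.
\end{proposition}

The function $H$ in the following proof is a form of the \'Ecalle--Voronin invariant of $g$, see \cite{Ec,Vo}.

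\proof Let $G$ be our map in the coordinate $\zeta=\frac3{10}\frac{r+1}{r-1}$. Since $g=\chi-\frac53\chi^2+\dots$, we have $G(\zeta)=\zeta+1+O(1/\zeta)$ at infinity. The symmetry of (\ref{cubic}) gives $G^{-1}(\zeta)=-G(-\zeta)$, so the remainder is in fact $O(\zeta^{-2})$.

The half-plane $\re\zeta\ge0$ corresponds to $|r|\ge1$, $r\ne1$. There
$$
r'=-\tfrac12+\sqrt{\tfrac{17}4-r^{-1}-r^{-2}},
$$
and the radicand has real part greater than $9/4$, so $\re r'>1$. Thus $G$ is holomorphic on the closed half-plane and maps it into the open one. By the minimum principle, $\re(G(\zeta)-\zeta)$ has a positive lower bound there. Note that $G'$ vanishes at the point $r=-2$.

For large $R$ and $|\im\zeta|>R$, the whole orbit $G^j(\zeta)$, $j\in\Z$, stays within distance 1 of the points $\zeta+j$. It follows that
$$
\psi(\zeta)=\prod_{j\ge0}G'(G^j(\zeta))
$$
is holomorphic and bounded for $\re\zeta\ge0$ and for $|\im\zeta|>R$. It has a zero in the right half-plane, and it tends to 1 as $\zeta\to+\infty$. For $\im\zeta>R$ we have
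$$
\psi(\zeta)/\psi(-\zeta)=e^{H(\zeta)},\qquad H(\zeta)=\sum_{j\in\Z}\log G'(G^j(\zeta)),
$$
and $H$ is bounded.

In the coordinate $\zeta$, the formal field $\sum\xi_j\chi^j\partial_\chi$ is $e^{-\eta}\partial_\zeta$, where $\eta$ is a series in $1/\zeta$ without constant term. Its invariance means that $\eta-\eta\circ G=\log G'$. Assume the bound on $\xi_j$. Bounds of this form survive convergent changes of variable and passage to the logarithm, so the coefficients of $\eta$ obey one too. Let $\eta_N$ be the sum of the first $N$ terms. The function $e_N=\log G'-\eta_N+\eta_N\circ G$ is $O(\zeta^{-N-2})$, and the maximum principle gives
$$
|e_N(\zeta)|\le C^NN^{N/3}|\zeta|^{-N-2},\qquad|\zeta|\ge R/2.
$$
By telescoping, $H=\sum_je_N\circ G^j$. Hence $|H(iy)|\le C^NN^{N/3}y^{-N}$ for large $y$. Taking $N=[y^2]$, we see that $H(iy)$ decays faster than every exponential. A bounded holomorphic function in a half-plane with this property is zero.

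Thus $\psi(\zeta)$ and $\psi(-\zeta)$ agree on the imaginary axis and define a bounded entire function. It is not constant, which contradicts Liouville's theorem.
\proofend

\section{Quadrics and analytic integrals}

\subsection{Complete integrability of all quadrics}

Put $\hat x=(x,1)$ and $\hat v=(v,0)$. A quadric is given by $B(\hat x,\hat x)=0$, where $B$ is a symmetric bilinear form on $V\oplus\R$. We exclude hyperplanes and their pairs, so that $B$ has rank at least 3. Let $\Gamma$ be the set of smooth non-singular points of the quadric, assumed non-empty.

\begin{theorem}\label{all}
There is a Poisson commutative algebra of polynomials in $(x,v)$, containing $\langle v,v\rangle$, whose elements are invariant under the reflection in $\Gamma$. It contains $n-1$ functions, homogeneous in $v$ and functionally independent, on each of the following spaces:\\
1) the spaces ${\cal L}_\pm$;\\
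2) the space of scaled light-like lines, if the metric is indefinite;\\
3) the space $T\Gamma$, where they are commuting integrals of the geodesic flow.
\end{theorem}

We pass to the limit from ellipsoids. The usual integrals may become dependent in the limit, and this is repaired by a version of Ziglin's lemma \cite{Zi}.

\begin{lemma}\label{zig}
Let $p,f_1,\dots,f_r$ be algebraically independent polynomials, homogeneous in $v$, with $p$ irreducible. Then $\R[f_1,\dots,f_r,1/p]$ contains $r$ polynomials, homogeneous in $v$, that are algebraically independent modulo $p$. They may be chosen to include any subset of the $f_i$ that is already independent modulo $p$.
\end{lemma}

\proof Take a relation $P(f)\equiv0$ modulo $p$ of least degree. We may assume that all its terms have the same degree in $v$. It involves some $f_j$ outside the given subset, and $\partial_jP(f)$ is not divisible by $p$. Replace $f_j$ by $P(f)/p$. The non-zero polynomial form $dp\wedge df_1\wedge\dots\wedge df_r$ is multiplied by $\partial_jP(f)/p$, so the power of $p$ dividing it drops by one. Hence the process terminates.
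\proofend

\paragraph{Proof of Theorem \ref{all}.} Let
$$
D_B=B(\hat x,\hat x)B(\hat v,\hat v)-B(\hat x,\hat v)^2 .
$$
This is the reduced equation of the irreducible variety of tangent lines, so it is an irreducible polynomial. Let $E$ be the matrix of the dual metric, bordered by zeros. Define polynomials $f_j(B,x,v)$ by
$$
\det(1+\lambda EB)\,D_{B(1+\lambda EB)^{-1}}=\sum_jf_j\lambda^j,\qquad f_0=D_B.
$$
For a generic ellipsoid $\sum x_i^2/a_i^2=1$ and the metric $\sum\tau_idx_i^2$, partial fractions show that $f_0,\dots,f_{n-2},\langle v,v\rangle$ span the same space as
$$
\tau_kv_k^2+\sum_{i\ne k}\frac{(x_iv_k-x_kv_i)^2}{\tau_ia_k^2-\tau_ka_i^2},\qquad k=1,\dots,n.
$$
These $n$ functions are independent, commute, and are invariant under reflection \cite{KT,JJ2}. The last two properties are algebraic identities: one in $B$, the other on the irreducible variety of pairs $(B,x)$ with $B(\hat x,\hat x)=0$. Ellipsoids form an open set, so the identities hold for all $B$.

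Join $B$ to a generic ellipsoid by a line $B+\eps B_1$. Apply Lemma \ref{zig} to our $n$ functions, as polynomials in $(\eps,x,v)$, with $p=\eps$, keeping $\langle v,v\rangle$ and $f_0$. Setting $\eps=0$, we obtain $n$ independent polynomials $\langle v,v\rangle,D_B,g_3,\dots,g_n$. By continuity, they commute and are invariant under the reflection in $\Gamma$. The required algebra consists of the polynomials that are rational functions of these.

Statement 1 follows from homogeneity. The independence in statements 2 and 3 follows from Lemma \ref{zig} with $p=\langle v,v\rangle$ and $p=D_B$, respectively; in the second case we keep $\langle v,v\rangle$. Finally, $T\Gamma$ is defined by the constraints $B(\hat x,\hat x)=B(\hat x,\hat v)=0$. On $T\Gamma$, a function invariant under reflection commutes with the first constraint. So the Dirac bracket of two such functions equals their ambient bracket, which is zero.
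\proofend

\subsection{The converse theorem}

\begin{theorem}\label{main}
Let $\Gamma\subset V^n$ be a connected real analytic hypersurface whose second fundamental form has rank at least 2 at some non-singular point. The following are equivalent:\\
1) $\Gamma$ lies on a quadric;\\
2) the billiard has $n-1$ independent commuting polynomial integrals on ${\cal L}_\pm$;\\
3) near some regular tangent line there are $n-1$ commuting meromorphic integrals, independent at a generic point;\\
4) near some regular tangent line there is a non-zero analytic integral vanishing on the tangent lines.
\end{theorem}

For a non-degenerate Hessian, the next lemma is the classical theorem of Maschke, Pick and Berwald, see \cite{NS}.

\begin{lemma}\label{pick}
Let $f$ be smooth, with Hessian of rank at least 2. If $q(y,\cdot)$ divides $c(y,\cdot)$ for all $y$, then the graph of $f$ lies locally on a quadric.
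\end{lemma}

\proof We have $f_{ijk}=l_if_{jk}+l_jf_{ik}+l_kf_{ij}$ for a smooth 1-form $l$. Put $A_{ip}=\partial_pl_i-l_il_p$. The symmetry of $f_{ijkp}$ in $k,p$ gives
$$
A_{ip}f_{jk}-A_{ik}f_{jp}+A_{jp}f_{ik}-A_{jk}f_{ip}+(A_{kp}-A_{pk})f_{ij}=0.
$$
Diagonalize the Hessian at a point, with $f_{11}f_{22}\ne0$, and let $a\in\{1,2\}$. The choice $i=j=k=a\ne p$ gives $3A_{ap}=A_{pa}$, whence $A_{12}=A_{21}=0$. The choice $j=k=a$ and $i,p\ne a$ gives $A_{ip}f_{aa}=A_{aa}f_{ip}$. So $A$ is proportional to the Hessian.

In particular, $l$ is closed. Write $l=-d\rho/\rho$ with $\rho>0$; then $\rho_{ij}=\kappa f_{ij}$ for a function $\kappa$. The tensor $\kappa_kf_{ij}$ is symmetric and the rank is at least 2, so $\kappa$ is constant. Thus $\rho=\kappa f+L$ with $L$ affine, and
$$
(\kappa f^2/2+Lf)_{ijk}=\rho f_{ijk}+\rho_if_{jk}+\rho_jf_{ik}+\rho_kf_{ij}=0.
$$
Hence $\kappa z^2/2+L(y)z$ equals a quadratic polynomial in $y$ on the graph.
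\proofend

\paragraph{Proof of Theorem \ref{main}.} Theorem \ref{all} gives $1\Rightarrow2$, and $2\Rightarrow3$ is clear.

Assume 3, with integrals $F_i$. Divided by a suitable power of an equation of $Q$, the form $dF_1\wedge\dots\wedge dF_m$ is analytic and non-zero at a generic point of $Q$. Near that point it defines an analytic Lagrangian foliation. Let $I=(I_1,\dots,I_m)$ be a submersion whose fibers are the leaves. The $dI_j$ are combinations of the $dF_i$ with meromorphic coefficients. Since $X(F_i)=0$, we get $X(I_j)=0$, so the $I_j$ are integrals. By Lemma \ref{tang}, $Q$ is a union of leaves. It is therefore given by an analytic equation $h(I)=0$, and 4 follows.

Assume 4. Move to a generic point of $Q$, where the rank of $q$ is at least 2 and the integral is $\pm h^k$ with $dh\ne0$. Changing the sign of $h$ if necessary, we have $h\circ\pi=\tau^2$, where $\tau/t$ is analytic and non-zero. The ratio $T^*\tau/\tau$ is a root of unity and equals 1 at $t=0$, so $\tau$ is invariant.

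Complete $h$ to analytic Darboux coordinates $(h,\phi,b)$, $b\in\R^{2m-2}$. Then $(\tau,\phi,b)$ are coordinates on $Z$, and $\pi^*\omega=2\tau\,d\tau\wedge d\phi+\omega_b$. The map $T$ commutes with the Hamiltonian flow of $h$, so
$$
T(\tau,\phi,b)=(\tau,\ \phi+\alpha(\tau,b),\ b+\beta(\tau,b)),\qquad\alpha,\beta=O(\tau).
$$
The terms containing $d\tau$ in the invariance of $\pi^*\omega$ give
$$
2\tau\,d_b\alpha+\omega_b\bigl(\partial_\tau\beta,\,d_b(b+\beta)\bigr)=0.
$$
Therefore $\beta=O(\tau^3)$.

Let $b$ range over a fixed small complex ball, and let $|\tau|\le c_0N^{-1/3}$ with $c_0$ small. The first $N$ iterates of $(\tau,b)\mapsto(\tau,b+\beta)$ then stay in the domain of $\alpha$ and $\beta$. We have
$$
(T^*-1)^j\phi=(T^*-1)^{j-1}\alpha,\qquad(T^*-1)^jb=(T^*-1)^{j-1}\beta,
$$
and the right sides do not involve $\phi$. So the sums of the first $N$ terms of (\ref{log}) for $X(\phi)$ and $X(b)$ are holomorphic in this region and bounded by $C2^N$. Since $X(\chi)=\chi_\phi X(\phi)+\chi_bX(b)$, the series $X(\chi)$ agrees modulo $t^{N+1}$ with a holomorphic function having a bound of the same form.

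Return to the coordinates $(y,u,t)$. The coefficient of $t^N$ in $X(\chi)$ is $P_N(y,u)/q(y,u)^N$. By Cauchy's inequality,
$$
|P_N(y,u)|\le C^NN^{N/3}
$$
on a complex polydisc independent of $N$. The degree of $P_N$ in $u$ is at most $3N$. By Cauchy's inequality again, its coefficients satisfy such a bound with a larger $C$, and so does $P_N(y,w)$ for every fixed complex $w$.

If $q(y,w)=0$ and $c(y,w)\ne0$, then Lemma \ref{poles} yields $|\xi_N|\le C^NN^{N/3}$, contrary to Proposition \ref{div}. Thus $c$ vanishes at all complex zeros of $q$. A quadratic form of rank at least 2 has no repeated factor, so $q$ divides $c$. By Lemma \ref{pick}, an open part of $\Gamma$ lies on a quadric. By analyticity, so does $\Gamma$.
\proofend

\begin{remark}
{\rm Analytic integrals cannot be replaced by smooth ones in 3 and 4: Melrose's normal form \cite{Me} provides these locally for every hypersurface. Oshima \cite{Os} showed by an example that the normal form need not be analytic. In our setting it can be analytic only for quadrics. Convex cones give further examples of integrability with non-analytic integrals \cite{MY}. Nor can the vanishing condition be dropped from 4, as hypersurfaces of revolution show.}
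\end{remark}

\begin{problem}
{\rm Does the theorem hold in rank 1? Cylinders show that this includes the local problem for plane curves.}
\end{problem}

\section{Smooth integrals}\label{smooth}

\subsection{Liouville tori of tangent lines}

In this section $\Gamma$ is a closed connected $C^\infty$ hypersurface with positive principal curvatures in Euclidean $\R^n$, $n\ge3$. A \emph{Liouville torus} is a compact connected set $\Lambda\subset Q$ that is a regular common level of $m$ commuting $C^\infty$ integrals, defined near $\Lambda$ in the space of lines. By Lemma \ref{tang}, a neighborhood of $\Lambda$ in $Q$ is an $(m-1)$-parameter family of such tori. The characteristics of $Q$ consist of the tangent lines to geodesics of $\Gamma$. In the angle coordinates on each torus they have a constant direction, a point of $\mathbf{RP}^{m-1}$. We call $\Lambda$ \emph{non-degenerate} if the map from tori to directions is a local diffeomorphism at $\Lambda$. This is the isoenergetic condition for the geodesic flow.

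\begin{theorem}\label{birk}
Let $\Lambda$ be a non-degenerate Liouville torus. The set of tangency points of its lines has a neighborhood in $\Gamma$ that lies on a quadric. Consequently, $\Gamma$ is an ellipsoid in each of the following cases:\\
1) the tangency points of all non-degenerate Liouville tori are dense in $\Gamma$;\\
2) $\Gamma$ is analytic and has one non-degenerate Liouville torus.
\end{theorem}

For smooth $\Gamma$, one torus can give no more than this, since the hypersurface may be deformed away from its tangency points.

Let us set up the notation. Take action-angle variables $(\theta,I)$ near $\Lambda$, with $\theta\in\T^m=\R^m/\Z^m$. Replace $I$ by coordinates $(a,h)$ such that $Q=\{h=0\}$ and $h\circ\pi=\tau^2$ on the space of chords. The map $T$ preserves $a$ and $\tau$, and translates $\theta$ by a smooth vector $\alpha(a,\tau)$ vanishing at $\tau=0$. Interchanging the ends of a chord changes the sign of $\tau$ and conjugates $T$ to its inverse, so $\alpha$ is odd in $\tau$. Reflection turns a line toward the normal by an angle of order exactly $\tau$. Hence $\partial_\tau\alpha(a,0)$ is a non-zero vector of the characteristic direction.

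By non-degeneracy, after renumbering the angles we may replace $(a,\tau)$ by $p=(s,\eta)$, where
$$
\alpha=s\,(1,\eta),\qquad s\in\R,\quad\eta\in\R^{m-1}.
$$
Let $\Lambda$ correspond to $(0,\eta_0)$. Denote by $\ell(\theta,p)$ the line with angle $\theta$ on the torus $p$. The line $\ell(\theta-\alpha/2,p)$ reflects to $\ell(\theta+\alpha/2,p)$ at a point $x(\theta,p)\in\Gamma$. Both $\ell$ and $x$ are smooth and \emph{even in $s$}. Moreover, $\det\partial_p\alpha=s^{m-1}$, and $\det\partial_pI$ is $s$ times a non-vanishing function.

Approximating the action-angle chart, choose an analytic chart near $\Lambda$ with values in $\T^m\times\R^m$. In it, $\ell$ is $(\theta,0)$ plus a periodic function. Fourier coefficients and bounds will refer to this periodic part. We call $\ell$ \emph{normalized} if the first $m$ components of the periodic part have zero mean. We arrange this by the choice of the origin on each torus.

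Finally, let the origin of $\R^n$ lie inside $\Gamma$. Let $\Phi$ be a smooth function with compact support, equal to 1 on $\Gamma$ and homogeneous of degree 1 near $\Gamma$. From now on, $c$ and $C$ denote positive constants.

\subsection{Tori with complex frequencies}

Non-real frequencies avoid the resonances, an idea that goes back to Arnold \cite{Ar}; see also \cite{CMS}. We let $p=p(z)$ depend on a small complex number $z$ in one of two ways:

(a) $p=(z,\eta)$ with $\eta$ real, so that $\alpha=z\Omega$, $\Omega=(1,\eta)$;

(b) $\alpha=\alpha_0+z\Omega$, where $\Omega$ is a fixed real vector and $\alpha_0$ ranges over a compact set of real frequencies with $s\ne0$.

Fix a large integer $N$, and put $\beta=|\im z|>0$. Define $\ell^0$ and $x^0$ by taking the Taylor polynomials of $\ell$ and $x$ in $p$, of degree $N$ and centered at $p(\re z)$, and keeping the Fourier modes $|k|\le1/\beta$. Write $\Sigma_d=\{|\im\theta|<d\}$ and $F^\pm(\theta)=F(\theta\pm\alpha/2)$.

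\begin{lemma}\label{kam}
Assume that $|k\cdot\Omega|\ge\beta^{5n}|k|^{-m}$ for all non-zero $k\in\Z^m$. Let $\Psi$ be a real function with $\|\Psi-\Phi\|_{C^{N+1}}\le\beta^N$. Assume that it extends holomorphically, with derivatives up to order $N+1$ bounded by a fixed constant, to the $C_1|z|^2$-neighborhood of $x(\T^m,p(0))$ in case (a), where $C_1$ is a sufficiently large constant, or to a fixed neighborhood of this set in case (b).

Then, for small $\beta$, there is a normalized holomorphic map $\ell^*$ on the convex hull of the strips $\Sigma_{\beta^2/4}\pm\alpha/2$ such that $\ell^{*-}$ reflects to $\ell^{*+}$ in the hypersurface $\Psi=1$, near $x^0$, and
$$
\ell^*-\ell^0=O(\beta^{N-C}).
$$
The exponent $C$ depends only on $n$. For fixed $\Psi$, the map $\ell^*$ is holomorphic in $z$.
\end{lemma}

The point of case (a) is that the lines are at distance $|z|$ from the real domain, while the mirror is needed only at distance $|z|^2$.

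\proof All exponents $C$ below are independent of $N$.

\emph{The approximate solution.} The maps $\ell^0,x^0$ have bounded derivatives of every order when $\im\theta$ and $p-p(\re z)$ are $O(\beta)$. At the real points $(\theta,p(\re z))$, their $N$-jets differ from those of $\ell,x$ by $O(\beta^N)$. Let $\theta\in\Sigma_{\beta^2}$ and $|p-p(z)|<\beta^2$. In case (a), evenness in $s$ gives
$$
x^0(\theta,p)=x(\re\theta,0,\eta)+O(|z|^2),
$$
and the same holds on the segment from $(\theta,p)$ to $(\re\theta,p(\re z))$. This determines $C_1$. In both cases $x^0$ stays well inside the domain of $\Psi$.

Consider the equations saying that $\Psi(x^0)=1$, that $x^0$ lies on both lines $\ell^{0\pm}$, and that their directions are mirror images. By Taylor's formula, they hold up to $O(\beta^N)$. With the same error, the derivative of $\Psi$ along $\ell^{0-}$ at $x^0$ is $s$ times a function bounded away from zero, and $|s|\ge c\beta$. So the reflection $R$ in $\Psi=1$ near $x^0(\theta)$ is a bounded holomorphic map on the $\beta^C$-neighborhood of $\ell^{0-}(\theta)$, and
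\begin{equation}\label{appr}
R(\ell^{0-})-\ell^{0+}=O(\beta^{N-C}).
\end{equation}
The map $R$ is exact symplectic: it changes the form $\langle x,dv\rangle$ by $d\langle x,v'-v\rangle$, where $x$ is the impact point.

\emph{The difference equation.} Write $F\lesssim e$ if $F$ is bounded by $(\beta d)^{-C}\sup|e|$ after the strip is narrowed by $d$. If $e$ has zero mean, then $F^+-F^-=e$ has a unique solution of zero mean, with coefficients $F_k=e_k/(2i\sin\pi k\cdot\alpha)$. Since $|\im k\cdot\alpha|\ge\beta^{5n+1}|k|^{-m}$, we have $F^\pm\lesssim e$. In particular, $F$ is holomorphic on the convex hull of the two shifted strips, with the same bound.

\emph{The Newton step.} We use the automatic reducibility method of \cite{LGJV}. Let $K$ be normalized and $\beta^C$-close to $\ell^0$, and put $e=R(K^-)-K^+$. Let $J$ be the matrix of $\omega$ at $K$, and set
$$
L=\partial_\theta K,\qquad\tilde L=\partial_p\ell^0\,(L^TJ\,\partial_p\ell^0)^{-1},\qquad P=(L,\tilde L).
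$$
For $K=\ell^0$, up to $O(\beta^{N-C})$, the matrix $L^TJL$ vanishes and $L^TJ\,\partial_p\ell^0$ is the Taylor polynomial of $\pm\partial_pI$. The determinant of the latter is at least $c\beta$ in modulus. Hence $P$ and $P^{-1}$ are $O(\beta^{-C})$.

The matrix $W=L^TJL$ represents an exact form, so it has zero mean. Since $R$ is symplectic, $W^+-W^-\lesssim e$, and therefore $W^\pm\lesssim e$. Also $DR\,L^-=L^++\partial_\theta e$ and $L^TJ\tilde L=1$. Using again that $R$ is symplectic, we obtain
$$
(P^+)^{-1}DR\,P^--\begin{pmatrix}1&S\\0&1\end{pmatrix}\lesssim e,
$$
where $S$ is the upper right block of the first matrix. Differentiating (\ref{appr}) in $p$ gives, for $K=\ell^0$,
$$
DR\,(\partial_p\ell^0)^-=(\partial_p\ell^0)^++L^+\partial_p\alpha+O(\beta^{N-C}).
$$
So, up to $O(\beta^{N-C})$, the block $S$ is the constant matrix $\pm\partial_p\alpha\,(\partial_pI)^{-1}$, with $\partial_pI$ replaced by its Taylor polynomial. Thus the mean of $S$ has an inverse of size $O(\beta^{-C})$. This persists for $K$ close to $\ell^0$.

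Write $e=L^+e_1+\tilde L^+e_2$. By exactness, the form $\langle x,dv\rangle$ has the same periods on $K^+$ and on $K^++e$. To first order in $e$, the difference of these periods is, up to sign, the mean of $(L^TJ)^+e=e_2+W^+e_1$. Hence the mean $\bar e_2$ satisfies $\bar e_2\lesssim e^2$. Solve
\begin{equation}\label{newton}
\zeta_2^+-\zeta_2^-=e_2-\bar e_2,\qquad\zeta_1^+-\zeta_1^-=e_1+S\zeta_2^-.
\end{equation}
Here the mean of $\zeta_2$ is chosen to make the second equation solvable. The mean of $\zeta_1$ is chosen to keep $K+P\zeta$ normalized; this is possible because the angular block of $L$ has mean 1. Then $(P\zeta)^\pm\lesssim e$, and the error of $K+P\zeta$ is $\lesssim e^2$.

\emph{Convergence and uniqueness.} Start with $\ell^0$ on $\Sigma_{\beta^2/2}$, and narrow the strip by $d_j=2^{-j-3}\beta^2$ at step $j\ge0$. The errors satisfy $\|e^{(j+1)}\|\le(\beta d_j)^{-C}\|e^{(j)}\|^2$. By (\ref{appr}), for large $N$ the process converges to the required $\ell^*$.

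If $\ell^*+P\zeta$ is another normalized solution with the same bound, then $\zeta$ satisfies the system (\ref{newton}) with data quadratic in $\zeta$. So $\zeta\lesssim\zeta^2$, and iteration gives $\zeta=0$. Finally, the construction can be run with one choice of $\ell^0$ for all parameters within $c\beta^2$ of $z$, and each step is holomorphic in the parameter. The choices of $\ell^0$ for these parameters differ by $O(\beta^N)$. By uniqueness they give the same solution, which is therefore holomorphic in $z$.
\proofend

\subsection{Analyticity of the hypersurface}

For small $r$, put
$$
U_r=\{\lambda\,x(\theta,0,\eta):\ \theta\in\T^m,\ |\eta-\eta_0|<r,\ |\lambda-1|<r\}.
$$
The map $(\theta,\eta)\mapsto x(\theta,0,\eta)$ is the projection of an open part of the unit tangent bundle of $\Gamma$, hence a submersion. So $U_r$ is open and contains the $c(r-r')$-neighborhood of $U_{r'}$ for $r'<r$. Fix a small $r_0$.

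\begin{proposition}\label{anal}
The function $\Phi$ is analytic in $U_{r_0/2}$.
\end{proposition}

We use the FBI transform, see \cite{De}:
$$
{\cal F}(x,\xi)=\int\Phi(x')\,e^{i\xi\cdot(x-x')-|\xi|(x-x')^2}dx'.
$$
It decreases faster than every power of $|\xi|$, uniformly in $x$. With $y=x-x'$, the inversion formula reads
\begin{equation}\label{inv}
\Phi(x)=\frac1{(2\pi)^n}\iint{\cal F}(x',\xi)\Bigl(\frac{2|\xi|}\pi\Bigr)^{n/2}e^{i\xi\cdot y-|\xi|y^2}\Bigl(1+\frac{i\xi\cdot y}{|\xi|}\Bigr)dx'd\xi.
\end{equation}
It follows, by convolving two Gaussians, from Lebeau's formula for the delta function, $(2\pi)^{-n}\int e^{i\xi\cdot y-|\xi|y^2/2}(1+i\xi\cdot y/(2|\xi|))\,d\xi$.

Put $M=2\sup|{\cal F}|$, and denote by $[r,\rho,\eps]$ the statement
$$
|{\cal F}(x,\xi)|\le Me^{-\rho|\xi|}+\eps\quad\mbox{for all }x\in U_r,\ \xi\in\R^n.
$$

\begin{lemma}\label{step}
There are $N$ and $\rho_0$ such that, for $r_0/2\le r\le r_0$, $\rho\le\rho_0$ and $0<\eps\le\rho^N$, the statement $[r,\rho,\eps]$ implies $[r-\rho^{1/8},\rho^{2/3},\eps^{3/4}]$.
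\end{lemma}

\proof Put $\mu=\rho^{1/8}$ and $\delta=c_1\rho^{1/2}$, with $c_1$ small. All constants are independent of $r,\rho,\eps$. We write $\eps'$ for any quantity $O(\eps^a)$, where $a<1$ can be made arbitrarily close to 1 by taking $N$ large and then $\rho_0$ small. Fixed negative powers of $\rho$ are absorbed in $\eps'$.

We shall repeatedly \emph{split} an expansion, in the following sense. Suppose that its coefficients $a_k$ decrease rapidly, uniformly in the parameters, and that
$$
|a_k|\le Cd^{-C}e^{-d\nu_k}+\eps',\qquad0\le\nu_k\le C|k|.
$$
Interpolate this bound with the rapid decrease. The coefficients for which the first term dominates are $e^{-d\nu_k/2}$ times a uniformly rapidly decreasing sequence. The factor $d^{-C}$ is harmless here, since $d^{-1}\le C|k|$ whenever $d\nu_k\ge1$. The other coefficients are $\eps'$ times such a sequence.

\emph{Step 1: a holomorphic mirror.} Let $\Psi$ be the part of the integral (\ref{inv}) over the set where $x'\notin U_r$ or $|{\cal F}|\le2Me^{-\rho|\xi|}$. This is a real function. On the complementary set $|{\cal F}|\le2\eps$. So $\Psi-\Phi=O(\eps^a)$ in every $C^j$, for every $a<1$. Moreover, $\Psi$ is holomorphic, with bounded derivatives, in the complex $c\rho$-neighborhood of $U_{r-\mu/4}$. Indeed, the growth $e^{2|\xi||\im x|}$ of the kernel is compensated by $\cal F$ when $x'\in U_r$. When $x'\notin U_r$, it is compensated by the Gaussian, since $\mu^2\gg\rho$.

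\emph{Step 2: Diophantine geodesics.} Call a function on an interval \emph{tame} if it differs by $\eps'$, in every $C^j$, from a real function that is holomorphic with bounded derivatives in a $c\delta$-neighborhood of the interval. Call $\eta$ \emph{good} if $|\eta-\eta_0|<r-\mu/2$ and $|k\cdot\Omega|\ge\rho^{2n+1}|k|^{-m}$ for all $k\ne0$. We claim that the geodesics on good tori are tame.

Define $\beta_*$ by $\beta_*^N=\eps^{1-1/N}$; then $\beta_*\ll\delta$. Case (a) of Lemma \ref{kam} applies for $|\re z|\le\delta$ and $\beta_*\le|\im z|\le\delta$. Put $\nu_k=|k\cdot\Omega|$. Since $\ell^*$ is bounded on both shifted strips, its Fourier coefficients satisfy
$$
|\ell^*_k(z)|\le Ce^{-\pi\nu_k|\im z|}.
$$
Let $|k|\le1/\beta_*$. By a cut-off in the zone $\beta_*\le|\im z|\le2\beta_*$, glue $\ell^*_k(z)$ to
$$
\sum_{j\le N}\frac{(i\im z)^j}{j!}\,\partial_s^j\ell_k(\re z,\eta).
$$
We obtain a function $a_k$ on the square $|\re z|,|\im z|\le\delta$, with the same exponential bound and with $a_k(0)=\ell_k(0,\eta)$. The derivative $\bar\partial a_k$ is $O(\beta_*^{N-C})=\eps'$, and it is supported in $|\im z|\le2\beta_*$.

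Apply the Cauchy--Pompeiu formula to $a_k(z)\exp(-\nu_kz^2/\delta)$. On the boundary of the square this function is $O(e^{-\delta\nu_k})$. On the support of $\bar\partial a_k$ the exponential factor is bounded. Hence
$$
|\ell_k(0,\eta)|\le Ce^{-\delta|k\cdot\Omega|}+\eps'.
$$
For $|k|>1/\beta_*$ this holds by smoothness. Splitting the Fourier series, we see that $\sigma\mapsto\ell(\theta+\sigma\Omega,0,\eta)$ is tame.

This is the family of tangent lines to a geodesic. If $y(\sigma)$ is the foot point of the line and $v(\sigma)$ its unit vector, the geodesic is $y-v\langle y',v'\rangle/\langle v',v'\rangle$. Both $|v'|$ and the speed of the geodesic are bounded below. So the geodesic is tame. By the inverse function theorem, it stays tame in the arc length parameter.

\emph{Step 3: all geodesics.} Fix $x_0\in U_{r-\mu}$. The level sets of $\Phi$ are homothetic to $\Gamma$. Choose a unit vector $u$, tangent to the level set at $x_0$, that corresponds to a torus with $|\eta-\eta_0|<r-\mu$. For $(b,e)\in\R^{2n}$ within $c\mu$ of $(x_0,u)$, let $\gamma(\sigma;b,e)$, $|\sigma|\le1$, be the unit speed geodesic of the level set of $\Phi$ that starts at $b$ along the tangential component of $e$. It lies in $U_{r-\mu/2}$. The map $(b,e)\mapsto\eta$ is a submersion. So the parameters with $\eta$ not good have measure $O(\rho^{2n+1})$, and their relative measure in any ball of radius $c\rho$ is $O(\rho)$.

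Replacing $\Phi$ by $\Psi$ changes $\gamma$ by $\eps'$. By Gronwall's inequality, the new curve is holomorphic and bounded for $(b,e)$ in a complex $c\rho$-neighborhood of the real parameters. Its $k$th Chebyshev coefficient in $\sigma$ is therefore a bounded holomorphic function of $(b,e)$. By Step 2, it is at most $Ce^{-c\delta k}+\eps'$ at the good parameters.

By integration in polar coordinates, every real parameter is the midpoint of a segment of length $c\rho$ on which the good ones have relative measure $1-o(1)$, as $\rho\to0$. Apply the two-constants theorem in the disc with this diameter. It gives the bound $C(e^{-c\delta k}+\eps')^{1-o(1)}$ at the midpoint. So a bound $Ce^{-c\delta k}+\eps'$ holds for the Chebyshev coefficients of $\gamma$ at all real parameters.

These coefficients have bounded derivatives of all orders in $b$. By the interpolation inequalities for derivatives, their first derivatives obey a bound of the same form, with a factor $\mu^{-1}$. Splitting the Chebyshev series shows that $\gamma$ and $\partial_b\gamma$ are tame on $|\sigma|\le1/2$.

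\emph{Step 4: shifting the contour.} Fix $\xi$. There is a unit vector $e$ with $|\xi\cdot e|\ge c\mu|\xi|$ that is either radial at $x_0$, or tangent and $c\mu$-close to $u$. Let $b$ range over the hyperplane through $x_0$ orthogonal to $e$. In the integral defining ${\cal F}(x_0,\xi)$, use the coordinates $x'=b+\sigma b/|b|$ in the first case and $x'=\gamma(\sigma;b,e)$ in the second, on the box $|\sigma|,|b-x_0|\le\mu^2$. The complement of the box contributes $O(e^{-c\mu^4|\xi|})$.

On the box, $|\xi\cdot\partial_\sigma x'|\ge c\mu|\xi|$. The point $x'$, the Jacobian and $\Phi(x')$ are tame functions of $\sigma$; the last one is affine. Replace them by their holomorphic approximations, at the cost of $\eps'(1+|\xi|)$. Now shift $\sigma$ by $\pm ic\delta$, choosing the sign for which $e^{-i\xi\cdot x'}$ decreases. Since $\delta^2\ll\mu\delta$, the integrand on the shifted segment is $O(e^{-c\mu\delta|\xi|})$. On the two vertical segments it is $O(e^{-c\mu^4|\xi|})$. Thus
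$$
|{\cal F}(x_0,\xi)|\le Ce^{-c\rho^{5/8}|\xi|}+\eps'(1+|\xi|).
$$
For small $\rho$, this implies the required bound when $\rho^{-2/3}\log2\le|\xi|\le\eps^{-1/8}$. For smaller $|\xi|$ use $|{\cal F}|\le M/2$, and for larger $|\xi|$ use the rapid decrease.
\proofend

\paragraph{Proof of Proposition \ref{anal}.} Let $\rho_j=\rho_0^{(3/2)^j}$, with $\rho_0$ so small that $\sum\rho_j^{1/8}<r_0/2$. By the rapid decrease of $\cal F$ and the choice of $M$, the statement $[r_0,\rho_j,\rho_j^N]$ holds for all large $j$. Each application of Lemma \ref{step} multiplies $\log\eps/\log\rho$ by $9/8$. After $j$ applications we get $[r_0/2,\rho_0,\rho_0^{N(9/8)^j}]$. Letting $j\to\infty$ gives $|{\cal F}|\le Me^{-\rho_0|\xi|}$ on $U_{r_0/2}$. By (\ref{inv}), $\Phi$ is analytic there.
\proofend

\subsection{Analyticity of the tori}

\paragraph{Proof of Theorem \ref{birk}.} For $p$ near $(0,\eta_0)$, we can now apply Lemma \ref{kam} with $\Psi=\Phi$. Suppose that $|k\cdot\Omega|\ge\kappa|k|^{-m}$ for a fixed $\kappa>0$. Then the lemma applies to all small non-real $z$. For real $\theta$, the functions $\ell^*(\theta,z)$ and $\ell^*(\theta+\alpha/2,z)$ tend to the corresponding values of $\ell$ as $\im z\to0$. By Morera's theorem they are holomorphic in a whole disc, with uniform radius and bound.

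Consider case (b), and view $\ell$ as a function of $(\theta,\alpha)$. It extends uniformly along the directions $(0,\Omega)$ and $(\Omega/2,\Omega)$. Taking $m$ independent vectors $\Omega$, we obtain $2m$ independent directions. Bernstein's theorem, see \cite{Si}, states that a function is analytic if it extends holomorphically in each variable separately, with uniform radius and bound. So $\ell$ is analytic for $s\ne0$.

Case (a) shows that $\ell(\theta,\cdot,\eta)$ is holomorphic and bounded in a fixed disc $|s|<4s_1$, for $(\theta,\eta)$ in a real set $A$ of positive measure. Expand
$$
\ell=\sum_ja_j(\theta,\eta)(s-s_1)^j.
$$
The $a_j$ are holomorphic and $O(C^j)$ in a complex neighborhood of a density point of $A$. On $A$ they are $O((3s_1)^{-j})$. By the theorem of Bedford and Taylor \cite{BT}, the function $\limsup j^{-1}\log|a_j|$ equals its upper semicontinuous regularization outside a pluripolar set. Such a set meets the real space in measure zero. So the regularization is at most $-\log(3s_1)$ at some point of $A$. By Hartogs' lemma, the series converges uniformly for $|s-s_1|\le2s_1$ and $(\theta,\eta)$ in a complex neighborhood of that point. Its sum equals $\ell$ for $0\le s\le s_1$, and is therefore even in $s$.

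Thus $(\theta,s^2,\eta)$ are analytic coordinates near some tangent line, and $s^2$ is an analytic integral vanishing on $Q$. By Theorem \ref{main}, the connected analytic hypersurface $\Gamma\cap U_{r_0/2}$ lies on a quadric.

This proves the first assertion and case 2. In case 1, $q$ divides the cubic form at a dense set of points of $\Gamma$, and hence at all points. By Lemma \ref{pick}, $\Gamma$ is locally a quadric. Being closed and connected, it is an ellipsoid.
\proofend

\begin{problem}
{\rm Can non-degeneracy be dropped from Theorem \ref{birk}? It fails, for example, for the sphere. It is used only to move the frequencies along straight lines, and for analytic data Theorem \ref{main} does not need it. One would also like a smooth theorem in indefinite signature, for tori that meet the singular set.}
\end{problem}

\begin{thebibliography}{99}

\bibitem{Ar} V. Arnold, Small denominators I. Izv. Akad. Nauk SSSR Ser. Mat. 25 (1961).

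\bibitem{ADK} A. Avila, J. De Simoi, V. Kaloshin, An integrable deformation of an ellipse of small eccentricity is an ellipse. Ann. of Math. 184 (2016).

\bibitem{BT} E. Bedford, B. A. Taylor, A new capacity for plurisubharmonic functions. Acta Math. 149 (1982).

\bibitem{Be} M. Berger, Seules les quadriques admettent des caustiques. Bull. Soc. Math. France 123 (1995).

\bibitem{BM1} M. Bialy, A. Mironov, Angular billiard and algebraic Birkhoff conjecture. Adv. Math. 313 (2017).

\bibitem{BM2} M. Bialy, A. Mironov, The Birkhoff--Poritsky conjecture for centrally-symmetric billiard tables. Ann. of Math. 196 (2022).

\bibitem{Bo} S. Bolotin, Integrable Birkhoff billiards. Vestnik Moskov. Univ. Ser. I Mat. Mekh. (1990).

\bibitem{CMS} C. Carminati, S. Marmi, D. Sauzin, There is only one KAM curve. Nonlinearity 27 (2014).

\bibitem{De} J.-M. Delort, F.B.I. transformation. Lecture Notes in Math. 1522, Springer, 1992.

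\bibitem{DR} V. Dragovi\'c, M. Radnovi\'c, Ellipsoidal billiards in pseudo-Euclidean spaces and relativistic quadrics. Adv. Math. 231 (2012).

\bibitem{Ec} J. \'Ecalle, Les fonctions r\'esurgentes II. Publ. Math. d'Orsay, 1981.

\bibitem{Fi} C. Fierobe, Only quadrics have pseudo-caustics. arXiv:2306.06757.

\bibitem{Gl} A. Glutsyuk, On polynomially integrable Birkhoff billiards on surfaces of constant curvature. J. Eur. Math. Soc. 23 (2021).

\bibitem{Gr} P. Gruber, Only ellipsoids have caustics. Math. Ann. 303 (1995).

\bibitem{JJ1} B. Jovanovi\'c, V. Jovanovi\'c, Geodesic and billiard flows on quadrics in pseudo-Euclidean spaces: L--A pairs and Chasles theorem. Int. Math. Res. Not. (2015); arXiv:1407.0555.

\bibitem{JJ2} B. Jovanovi\'c, V. Jovanovi\'c, Virtual billiards in pseudo-Euclidean spaces: discrete Hamiltonian and contact integrability. arXiv:1510.04037.

\bibitem{KS} V. Kaloshin, A. Sorrentino, On the local Birkhoff conjecture for convex billiards. Ann. of Math. 188 (2018).

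\bibitem{KT} B. Khesin, S. Tabachnikov, Pseudo-Riemannian geodesics and billiards. Adv. Math. 221 (2009).

\bibitem{KT2} B. Khesin, S. Tabachnikov, Contact complete integrability. Regul. Chaotic Dyn. 15 (2010).

\bibitem{LGJV} R. de la Llave, A. Gonz\'alez, \`A. Jorba, J. Villanueva, KAM theory without action-angle variables. Nonlinearity 18 (2005).

\bibitem{MM} S. Marvizi, R. Melrose, Spectral invariants of convex planar regions. J. Differential Geom. 17 (1982).

\bibitem{Me} R. Melrose, Equivalence of glancing hypersurfaces. Invent. Math. 37 (1976).

\bibitem{MY} A. Mironov, S. Yin, Integrability of billiards inside cones as a discrete-time Hamiltonian system. arXiv:2603.28347.

\bibitem{NS} K. Nomizu, T. Sasaki, Affine differential geometry. Cambridge Univ. Press, 1994.

\bibitem{O1} OpenAI, Continuous phase foliations create analytic caustic collars. Preprint, September 2026, github.com/openai/math.

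\bibitem{O2} OpenAI, Rigidity of smooth billiards with a continuous caustic collar. Preprint, September 2026, github.com/openai/math.

\bibitem{Os} T. Oshima, On analytic equivalence of glancing hypersurfaces. Sci. Papers College Gen. Ed. Univ. Tokyo 28 (1978).

\bibitem{Si} J. Siciak, Separately analytic functions and envelopes of holomorphy of some lower dimensional subsets of ${\mathbf C}^n$. Ann. Polon. Math. 22 (1969).

\bibitem{Vo} S. Voronin, Analytic classification of germs of conformal mappings $({\mathbf C},0)\to({\mathbf C},0)$ with identity linear part. Funct. Anal. Appl. 15 (1981).

\bibitem{Zi} S. Ziglin, Branching of solutions and nonexistence of first integrals in Hamiltonian mechanics I. Funct. Anal. Appl. 16 (1982).

\end{thebibliography}
\end{document}
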